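# The arithmetic inner product formula over an imaginary quadratic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an arithmetic inner product formula on the non-compact unitary Shimura varieties of signature $(2r-1,1)$ attached to an imaginary quadratic field. It expresses the height of arithmetic theta lifts on the toroidal compactification by the central derivative $L'(\frac12,\pi)$. Here $\pi$ is a tempered holomorphic cuspidal representation of $\mathrm U(r,r)$ of weight $2r$ and root number $-1$, spherical at the non-split primes and arbitrarily ramified at the split ones. As an application, a simple central zero produces a homologically trivial cycle of infinite order, as predicted by Beilinson and Bloch.

## 1 Introduction

In [H], Hofmann expanded the singular theta lift of [FH] at a cusp, working in the mixed model of the Weil representation. He raised the question of how these Green forms behave at the boundary. This matters because Green forms serve to compute heights of special cycles, and over an imaginary quadratic field the Shimura varieties are not compact. In signature $(n-1,1)$, heights of special divisors against CM cycles were computed in [BHY] and [BHKRY].

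A central prediction of Kudla's program [K] concerns cycles of codimension $r$ when $n=2r$. This is the *arithmetic inner product formula*, a Gross–Zagier formula of higher rank, conjectured for unitary groups by Liu [L1] and proved by him for $r=1$ [L2]. Li and Liu [LL1, LL2] proved it in higher rank, under local and modularity hypotheses, for CM extensions of a totally real field $F\neq\mathbb Q$; see also [Chi]. The condition $F\ne\mathbb Q$ makes the Shimura variety compact, and it is also assumed in Qiu's recent work [Q]. To our knowledge, no case with $r>1$ was known over $\mathbb Q$. The present paper treats $F=\mathbb Q$.

There are two obstacles. The theta forms are singular along the toroidal boundary, so the usual comparison of Green currents fails. Moreover, the vanishing theorem that controls the bad fibers in [LL2] is proved only for proper models. We remove both obstacles with one linear condition on the Schwartz function at a split prime.

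- At a cusp, the condition removes the term $\eta=0$ of the mixed model. We then show that no mass escapes to the boundary when the theta forms are contracted onto the cycles.
- In a fiber with Drinfeld level structure, it makes the reduction of the special cycle vanish as a cycle. No trace formula is needed.

The overall strategy, including test functions of regular support, is that of Liu and of Li and Liu. We use the arithmetic Siegel–Weil formula for nonsingular coefficients [L1, LZ, LL2], in the form assembled by Chen [C]. The device of making the Eisenstein kernel holomorphic by subtracting a pairing of two theta series is due to Qiu [Q] in the compact case. Our cusp coordinates and mixed model follow [H].

Several questions remain open. We treat only the minimal weight and allow no ramification at non-split primes, which forces $r$ to be odd. The formula is proved for a class of test functions large enough to detect $L'(\frac12,\pi)$, not for all of them. Finally, we leave its non-zero constant unevaluated.

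### 1.1 Overview of results

Let $\mathbb F$ be an imaginary quadratic field in which $2$ splits. Let $r\ge3$ be odd, $n=2r$, and $G'=\mathrm U(r,r)$. Let $\pi$ be a cuspidal automorphic representation of $G'(\mathbb A)$ such that

- $\pi_\infty$ is the holomorphic discrete series of scalar weight $n$, and every $\pi_p$ is tempered;
- at each non-split prime, $\pi_p$ has a non-zero vector fixed by the stabilizer of $\mathcal O_{\mathbb F,p}^{\,n}$.

Under these conditions the standard $L$-function has root number $(-1)^r=-1$ [LL2, §1.1].

Fix a finite set $R$ of split primes containing those where $\pi$ ramifies and two further primes $p_1,p_2$. Call $p\in R$ *exceptional* if $|\cdot|^{1/2}$ or $|\cdot|^{-1/2}$ occurs in the supercuspidal support of the representation $\pi_p$ of $\mathrm{GL}_n(\mathbb Q_p)$.

Section 2 defines the compactified Shimura variety $\overline{\mathrm{Sh}}_K$ over $\mathbb F$, the closures $Z_T(\phi)$ of its special cycles, their arithmetic intersection pairing $\langle\,,\rangle$, and *admissible pairs* of Schwartz functions. The arithmetic theta lift $\Theta(f,\phi)$ is a finite linear combination of special cycles, defined in Section 6 without a modularity hypothesis.

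**Theorem 1.1.** *Let $(\phi_1,\phi_2)$ be an admissible pair.*

1. *The cycles $Z_T(\phi_i)$ are homologically trivial. The numbers $\langle Z_{T_1}(\phi_1),Z_{T_2}(\phi_2)\rangle$ are the Fourier coefficients of a hermitian modular form of weight $n$ in two variables, holomorphic in the first and antiholomorphic in the second.*

2. *For factorizable $f_1,f_2\in\pi$ of lowest weight at infinity,*
$$\big\langle\Theta(f_1,\phi_1),\Theta(f_2,\phi_2)\big\rangle=C_K\,\frac{L'(\frac12,\pi)}{b(0)}\prod_v\mathfrak Z_v(f_{1,v},f_{2,v},\phi_{1,v},\phi_{2,v}).$$
*Here $C_K\neq0$ depends only on the Shimura variety, and $b$ and $\mathfrak Z_v$ are the normalizing factor and the normalized local integrals of the doubling method. The left side is the Beilinson–Bloch height whenever that height is defined.*

3. *There are data for which every $\mathfrak Z_v$ is non-zero. If no prime of $R$ is exceptional, they can be chosen so that the Beilinson–Bloch height is defined.*

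Let $\mathbb T$ be the spherical Hecke algebra at the split primes outside $R$, and let $\mathfrak m_\pi\subset\mathbb T$ be the maximal ideal of the theta lift of $\pi$. Write $\mathrm{CH}^r(\cdot)^0_{\mathbb C}$ for the homologically trivial part of the Chow group. The next statement holds whether or not there are exceptional primes.

**Corollary 1.2.** *If $L'(\frac12,\pi)\ne0$, then for some level $K$ that is maximal outside $R$,*
$$\big(\mathrm{CH}^r(\overline{\mathrm{Sh}}_K)^0_{\mathbb C}\big)_{\mathfrak m_\pi}\neq0 .$$

**Example 1.3.** Let $E/\mathbb Q$ be an elliptic curve without complex multiplication whose bad primes split in $\mathbb F$. By [NT] and descent, as in [LL2, §1.1], $\mathrm{Sym}^{2r-1}E_{\mathbb F}$ comes from such a $\pi$. Thus the corollary applies whenever $L(s,\mathrm{Sym}^{2r-1}E_{\mathbb F})$ has a simple zero at $s=r$.

Section 3 treats the finite places, and Sections 4 and 5 the archimedean place. The results are proved in Section 6. The local calculation needed for part 3 is postponed to Section 7.

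## 2 Setup and notation

### 2.1 A hermitian space

Since $r$ is odd, there is a hermitian space $V$ over $\mathbb F$ of signature $(n-1,1)$ containing a lattice $L$ that is self-dual for the trace form. The hermitian form is linear in its second argument. Put $G=\mathrm U(V)$, and let $\mathbb D$ be the space of negative lines in $V_\infty$. The Gram matrix of a tuple $x$ is denoted $T(x)$.

If $p=\mathfrak p\bar{\mathfrak p}$ splits, then $V_p=V_{\mathfrak p}\oplus V_{\bar{\mathfrak p}}$. The two summands are isotropic and dual to each other, and $G(\mathbb Q_p)\simeq\mathrm{GL}_n(\mathbb Q_p)$. We take $K=\prod K_p$, where $K_p$ is the stabilizer of $L_p$ for $p\notin R$ and a sufficiently small principal congruence subgroup for $p\in R$.

The Weil representation of $\mathrm U(j,j)$ on $\mathcal S(V_{\mathbb A}^j)$ is taken with trivial splitting characters. Thus
$$\omega(n(b)m(a))\phi(x)=e(\operatorname{tr}bT(x))\,|\det a|_{\mathbb F}^r\,\phi(xa).$$
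For $g=n(b)m(a)k$ in the real group, put
$$\mathcal W_T(g)=\chi(k)\,|\det a|^{n}\,e(\operatorname{tr}bT)\,e^{-2\pi\operatorname{tr}(a^*Ta)},$$
where $\chi$ is the character of weight $n$ of the maximal compact subgroup.

**Definition 2.1.** A function $\phi\in\mathcal S(V_p^r)$ is *reduced at $\mathfrak p$* if, for every line $\ell\subset V_{\bar{\mathfrak p}}$ and every $x\in V_p^r$ orthogonal to $\ell$,
$$\int_{\ell^r}\phi(x+\alpha)\,d\alpha=0.$$

**Definition 2.2.** A pair of non-zero factorizable functions $\phi_1,\phi_2\in\mathcal S(V_{\mathbb A_f}^r)^K$ is *admissible* if:

- (A1) at each non-split prime, both are the characteristic function of $L_p^r$;
- (A2) for $p=p_1,p_2$, one has $\det T(x_1,x_2)\ne0$ on $\operatorname{supp}\phi_{1,p}\times\operatorname{supp}\phi_{2,p}$;
- (A3) for each $p\in R$, the function $\phi_{1,p}$ is reduced at one prime above $p$ and $\phi_{2,p}$ is reduced at the other.

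On the component of the Shimura variety indexed by $h\in G(\mathbb A_f)$, sums over $V^r$ carry the weight $\phi(h^{-1}x)$. We suppress $h$, since (A2) and (A3) are invariant under translation.

### 2.2 Schwartz forms

Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $\mathfrak z$ be a local holomorphic generator of the tautological line on $\mathbb D$. For $x\in V_\infty$ and $c>0$, set
$$s=(x,\mathfrak z),\qquad u=-\frac{c}{4\pi}(\mathfrak z,\mathfrak z),\qquad\lambda=\log u,$$
and define
$$\psi_c(x)=e^{-|s|^2/u},\qquad\varphi_c(x)=\psi_c(x)\Big(\frac{i}{2\pi u}(ds-s\,\partial\lambda)\wedge\overline{(ds-s\,\partial\lambda)}+dd^c\lambda\Big).\tag{2.1}$$
These do not depend on $\mathfrak z$. For a tuple $x$, put
$$\varphi_c(x)=\bigwedge_i\varphi_c(x_i),\qquad\psi_c(x)=\sum_i\psi_c(x_i)\bigwedge_{j\ne i}\varphi_c(x_j).$$
The forms $\varphi_c$ are closed, and
$$c\,\partial_c\varphi_c=dd^c\psi_c.\tag{2.2}$$
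If the $x_i$ are linearly independent, then as $c\to0$ the form $\varphi_c(x)$ has locally bounded mass and tends to the current of integration over $\mathbb D_x=\{z:z\perp x\}$.

The form $\varphi_{KM}(x)=\varphi_1(x)e^{-2\pi\operatorname{tr}T(x)}$ is the Schwartz form of Kudla and Millson [KM], of weight $\chi$. For a single vector, $\psi_1(x)e^{-2\pi(x,x)}$ is the kernel of [FH, H] in this signature, up to normalization. The Green form of Garcia and Sankaran [GS] is $\int_0^1\psi_c\,dc/c$. It agrees with the star product of Kudla's Green functions modulo $\partial$ and $\bar\partial$.

### 2.3 Integral models and special cycles

Let $\mathrm{Sh}_K$ be the Shimura variety of $G$ over $\mathbb F$, and $\overline{\mathrm{Sh}}_K$ its smooth toroidal compactification. Let $X\subset\overline X$ be their base changes to the Hilbert class field, viewed as $\mathbb F$-schemes. We write $X(\mathbb C)$ for the points over a fixed embedding of $\mathbb F$.

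The variety $X$ is a coarse moduli space of pairs $(A_0,A)$ with polarization and level structure. Here $A_0$ is an elliptic curve with multiplication by $\mathcal O_{\mathbb F}$, and $A$ has signature $(n-1,1)$. Let $\mathcal X/\mathcal O_{\mathbb F}$ be the model of [RSZ1, RSZ2], exotic smooth at the ramified primes and with Drinfeld level structure above $R$. We use two known facts.

**(M1)** The model $\mathcal X$ is regular, and smooth outside $R$. It has a projective toroidal compactification $\overline{\mathcal X}$ [La, MP]. Along the boundary, $\mathcal X\subset\overline{\mathcal X}$ is étale locally $\mathcal C\times\mathbb G_m\subset\mathcal C\times\mathbb A^1$. Hence $\overline{\mathcal X}$ is also regular, and smooth outside $R$. On the boundary, $A$ becomes an extension of a CM abelian scheme $B$ of dimension $n-2$ by a torus of rank one over $\mathcal O_{\mathbb F}$. The boundary is finite over the space of such extension classes, which has relative dimension $n-2$.

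**(M2)** Let $\mathfrak p\mid p\in R$, and let the level $p^m$ vary; see [HT, III.4, IV.1–2], [Ma] and [LL2, §4]. The group $G(\mathbb Q_p)$ acts on the tower of models by finite flat maps. In the fiber at $\mathfrak p$, the group $A[\bar{\mathfrak p}^\infty]$ has dimension one. The reduced fiber is a union of smooth divisors $Y_{m,\ell}$, indexed by lines $\ell\subset V_{\bar{\mathfrak p}}$ modulo $p^m$. The ordinary locus $I_{m,\ell}\subset Y_{m,\ell}$ is dense, and on it $\ell$ is the kernel of the Drinfeld structure. The unipotent radical $N_\ell$ of the stabilizer of $\ell$ acts trivially on the tower $(I_{m,\ell})_m$.

A neighborhood of the boundary in this fiber is ordinary. By (M1), the closures $\overline Y_{m,\ell}$ are therefore smooth as well.

For a positive definite hermitian $r\times r$ matrix $T$, let $Z_T(\phi)$ be the closure in $\overline X$ of the special cycle uniformized by $\sum_{T(x)=T}\phi(x)\mathbb D_x$. It is pulled back from $\overline{\mathrm{Sh}}_K$. Put $Z_T(\phi)=0$ for all other $T$. We write $\mathcal Z_T(\phi)$ for the Zariski closure in $\overline{\mathcal X}$.

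### 2.4 Heights

A homologically trivial cycle $Z$ of codimension $r$ on $\overline X$ has a Green current $g$ with $dd^cg+\delta_Z=0$. Together with the Zariski closure $\mathcal Z$, it defines a class $\widehat Z$ in the arithmetic Chow group of $\overline{\mathcal X}$ [GiS]. We put
$$\langle Z_1,Z_2\rangle=\widehat{\deg}\,(\widehat Z_1\cdot\widehat Z_2),$$
extended to complex coefficients so that it is conjugate-linear in $Z_2$.

Call a cycle on $\overline{\mathcal X}$ *neutral at $\mathfrak p$* if it has intersection number zero with all cycles of complementary dimension in the fiber at $\mathfrak p$. At a smooth fiber, this holds for every extension of a homologically trivial cycle.

Suppose that $Z_1$ and $Z_2$ both have extensions that are neutral everywhere. Their *Beilinson–Bloch height* is then defined by using these extensions in place of the closures [Be, Bl]. It depends only on the rational equivalence classes. Such extensions are conjectured to exist always, and they do exist for rationally trivial cycles.

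**Lemma 2.3.** *Suppose that at each prime at least one of $\mathcal Z_1,\mathcal Z_2$ is neutral. Then $\langle Z_1,Z_2\rangle$ equals the Beilinson–Bloch height whenever that is defined. In particular, it vanishes if both cycles are rationally trivial.*

*Proof.* At a prime where $\mathcal Z_1$ is neutral, we need not correct $\mathcal Z_1$, and the vertical correction to $\mathcal Z_2$ contributes zero. The other case is symmetric. ∎

### 2.5 Eisenstein series

Let $\Phi\in\mathcal S(V_{\mathbb A_f}^n)^K$ be the characteristic function of $L_p^n$ at every non-split prime. Complete it by the Gaussian of the positive definite space at infinity. Let $E(g,s,\Phi)$ be the resulting incoherent Siegel Eisenstein series on $\mathrm U(n,n)$. It vanishes at $s=0$. We need three known results.

**(E1)** *There is a constant $C_K\ne0$ such that, for nonsingular $T$ and real $g=n(b)m(a)k$,*
$$C_K\,E'_T(g,0,\Phi)=\big(I_f(T,\Phi)+I_\infty(T,a,\Phi)\big)\mathcal W_T(g),$$
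*where*
$$I_\infty(T,a,\Phi)=\int_0^1\!\int_{X(\mathbb C)}\sum_{T(x)=T}\Phi(x)\,\psi_c(xa)\,\frac{dc}c.$$
Here $I_f(T,\Phi)$ is the arithmetic degree, weighted by $\Phi$, of the part with Gram matrix $T$ in the derived intersection of $n$ Kudla–Rapoport divisors on $\mathcal X$.

At maximal level and for the characteristic function of $L^n$, this is stated in [C, Part I, §1.3]. It is deduced in Part IV from [L1, LZ, LL2]. The general case follows. Indeed, $E'_T$ and $\operatorname{vol}(K)(I_f+I_\infty)$ are invariant distributions in each split component of $\Phi$, supported on the single orbit $T(x)=T$. So both are multiples of the orbital integral. The factor is determined by the characteristic function, after scaling $x$ by a product of split primes to make $T$ integral at these primes.

In a nonsingular coefficient the derivative never falls on a split prime. Hence translating $g$ at split primes has the same effect as translating $\Phi$.

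**(E2)** *Suppose that $\Phi_p$ is supported on $\det T(x)\ne0$ and $g_p=1$ for $p=p_1,p_2$. Then $E'_T(g,0,\Phi)=0$ for singular $T$* [L2, §2], [LL1, §3].

**(E3)** Let $\iota:G'\times G'\to\mathrm U(n,n)$ be the doubling embedding, so that $\iota(g_1,g_2)$ sends $\phi_1\otimes\bar\phi_2$ to $\omega(g_1)\phi_1\otimes\overline{\omega(g_2)\phi_2}$. Then
$$\iint E'\big(\iota(g_1,g_2),0,\phi_1\otimes\bar\phi_2\big)\overline{f_1(g_1)}f_2(g_2)\,dg_1dg_2=\frac{L'(\frac12,\pi)}{b(0)}\prod_v\mathfrak Z_v .$$
Up to a non-zero factor, $\mathfrak Z_v$ is the absolutely convergent integral
$$\int_{G'(\mathbb Q_v)}\langle\omega(g)\phi_{1,v},\phi_{2,v}\rangle\,\overline{\langle\pi_v(g)f_{1,v},f_{2,v}\rangle}\,dg.\tag{2.3}$$
It is non-zero at infinity and for spherical data, and it equals $1$ almost everywhere. See [Y], [LL1, §3] and [LL2, §3]. These analytic statements do not use $F\neq\mathbb Q$.

## 3 Special cycles at the finite places

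**Proposition 3.1.** *Let $\mathfrak p\mid p\in R$, and suppose that $\phi_p$ is reduced at $\mathfrak p$. Then $\mathcal Z_T(\phi)$ is neutral at $\mathfrak p$, and $Z_T(\phi)$ is homologically trivial.*

*Proof.* We may assume $T>0$. We show that the proper intersection of $\mathcal Z_T(\phi)$ with each divisor $\overline Y_{m,\ell}$ is the zero cycle.

*The ordinary locus.* Fix $\ell$ and the components of $\phi$ away from $p$. For arbitrary $\xi\in\mathcal S(V_p^r)$ and large $m$, put
$$\rho(\xi)=\mathcal Z_T(\xi\otimes\phi^p)\cdot I_{m,\ell}.$$
Flat pullback commutes with Zariski closure and with these intersections. Hence $\rho$ is a well-defined linear map into the direct limit of the groups of cycles on the $I_{m,\ell}$. The transition maps of this limit are injective. By (M2), $\rho$ is $N_\ell$-invariant.

We claim that $\rho$ is supported on the closed set
$$\Sigma=\{x\in V_p^r:T(x)=T,\ x\perp\ell\}.$$
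Take a point of the special cycle over a discrete valuation ring, with reduction in $I_{m,\ell}$. The group $A_0[\mathfrak p^\infty]$ is connected, so the homomorphisms $x_i$ map it into the connected part of $A[\mathfrak p^\infty]$. By duality, $x$ is orthogonal to the Tate module of the connected part of $A[\bar{\mathfrak p}^\infty]$. This is a line congruent to $\ell$ modulo $p^m$. If $\operatorname{supp}\xi$ misses $\Sigma$, compactness excludes such points for large $m$. This proves the claim.

For $x\in\Sigma$, the $\mathfrak p$-components of $x$ are fixed by $N_\ell=\operatorname{Hom}(V_{\bar{\mathfrak p}}/\ell,\ell)$. The $\bar{\mathfrak p}$-components are linearly independent modulo $\ell$, because $T$ is nonsingular. So the $N_\ell$-orbit of $x$ is $x+\ell^r$. By Definition 2.1, $\phi_p|_\Sigma$ has integral zero on every orbit. As it has compact support, its average over a large compact subgroup of $N_\ell$ is zero. Hence $\rho(\phi_p)=0$.

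*The complement.* Let $\mathcal Z$ be the closure of an irreducible special cycle. Its fiber at $\mathfrak p$ has pure dimension $r-1$. The scheme $\mathcal Z\cap\mathcal X$ is a finite image of a component of the analogous model for $\mathrm U(x^\perp)$. So ordinary points are dense in its fiber.

On the normalization of $\mathcal Z$, a multiple of $x$ extends to a homomorphism from $A_0^r$ to the semi-abelian scheme $A$. At a boundary point, the induced map $A_0^r\to B$ has finite kernel and splits the pulled-back extension. This confines the extension class to a subgroup of dimension $(n-2)-r=r-2$. By (M1), no component of the fiber of $\mathcal Z$ lies in the boundary.

Thus every component of that fiber meets the ordinary locus of $\mathcal X$, and $\mathcal Z_T(\phi)\cdot\overline Y_{m,\ell}=0$.

*Conclusion.* Every irreducible vertical cycle at $\mathfrak p$ lies in some smooth $\overline Y_{m,\ell}$, so neutrality follows from the projection formula. Next, consider the étale class of $\mathcal Z_T(\phi)$ in $H^{2r}$ of the geometric special fiber. It vanishes on each component, so it lies in the part of weight less than $2r$. As a cycle class, it is also a Frobenius eigenvector of weight $2r$. Hence it is zero, and so is its image in the cohomology of the generic fiber. ∎

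Now let $(\phi_1,\phi_2)$ be admissible. Fix hermitian $r\times r$ matrices $T_1,T_2$, and put $Z_i=Z_{T_i}(\phi_i)$ and $\Phi=\phi_1\otimes\bar\phi_2$. The symbol $\sum_T'$ denotes a sum over nonsingular $T$ with diagonal blocks $T_1,T_2$.

**Proposition 3.2.** *The cycles $Z_1,Z_2$ are disjoint on $\overline X$. The finite part of $\langle Z_1,Z_2\rangle$ is $\sum_T'I_f(T,\Phi)$.*

*Proof.* Consider a common point of $\mathcal Z_1$ and $\mathcal Z_2$. Choose $p\in\{p_1,p_2\}$ different from its residue characteristic.

Suppose the point is on the boundary. The toric part of $A$ defines an isotropic line in $V_p$, well defined up to $K_p$. Since $A_0$ has good reduction, the image of its Tate module is fixed by inertia and hence orthogonal to the toric part. The supports of the $\phi_{i,p}$ are $K_p$-stable. So one and the same line is orthogonal to some $x_1\in\operatorname{supp}\phi_{1,p}$ and some $x_2\in\operatorname{supp}\phi_{2,p}$. This contradicts (A2).

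At an interior point, (A2) shows that $A$ is $\mathcal O_{\mathbb F}$-linearly isogenous to $A_0^n$. The signature excludes this in characteristic zero. At a split prime it is excluded by the dimensions of the $\mathfrak p$-divisible groups.

At a non-split prime the fiber is smooth and both cycles are homologically trivial. We may therefore change their extensions by vertical cycles. Replace the closures by the Kudla–Rapoport classes, extended to the closures of their supports. The argument above shows that these supports do not meet on the boundary either. The intersection number is then $\sum'_TI_f(T,\Phi)$ by definition. ∎

## 4 Passage to the mixed model

Fix a cusp, given by isotropic vectors $\ell,\ell'\in V$ with $(\ell,\ell')=1$. The complement $W=\ell^\perp\cap\ell'^\perp$ is positive definite. We use the Siegel domain coordinates
$$\mathfrak z=\ell'+i\tau\ell+\sigma,\qquad y=-(\mathfrak z,\mathfrak z)=2\operatorname{Im}\tau-(\sigma,\sigma).$$
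Local coordinates on $\overline X(\mathbb C)$ are $\sigma$, which may be kept in a compact set, and $q=e(\tau/N)$ for some $N>0$. Thus $y\asymp-\log|q|$. Extend $y$ from the cusps to a positive smooth function on $X(\mathbb C)$.

Norms $|\cdot|$ and $O$-estimates of forms refer to the invariant metric. *Mass* means the $L^1$-norm for a smooth metric on $\overline X(\mathbb C)$. In the invariant metric, $\partial_\sigma$ is bounded and $\partial_q$ has length $O(|q|^{-1}y^{-1})$. Therefore
$$\text{a bounded form has coefficients }O(|q|^{-2}y^{-2})\text{ in the coordinates }(\sigma,q).\tag{4.1}$$
This applies to products of $\partial\log y$, $\bar\partial\log y$ and $dd^c\log y$. Let $\mathcal B$ be the Banach space of continuous $(r,r)$-forms $\nu$ on $X(\mathbb C)$ with $\|\nu\|=\sup y^2|\nu|<\infty$.

Write $x\in V^r$ as $\alpha\ell+x_0+\beta\ell'$. Fourier transformation in $\alpha$ leads to the mixed model, with variables $x_0$ and $\eta=[\beta,\beta']$; compare [H, §3]. The group $G'$ acts linearly on $\eta$, and through the Weil representation of $W$ on $x_0$. The element $a(t)$ of the split torus of $G(\mathbb R)$ sends $\widehat F(\eta,x_0)$ to $t^{2r}\widehat F(t\eta,x_0)$.

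In this section $\phi$ is one member of an admissible pair. It is reduced at some $\mathfrak p$. Integrating first over the $\bar{\mathfrak p}$-component of $\alpha$ gives
$$\widehat\phi(0,x_0)=\int\phi(\alpha\ell+x_0)\,d\alpha=0\quad\text{for all }x_0.\tag{4.2}$$

### 4.1 The theta function

Put $\theta(g,\phi)=\sum_{x\in V^r}\omega(g)(\varphi_{KM}\otimes\phi)(x)$.

**Lemma 4.1.** *The map $g\mapsto\theta(g,\phi)$ is a continuous function of moderate growth from $G'(\mathbb Q)\backslash G'(\mathbb A)$ to $\mathcal B$. For $f\in\pi$,*
$$\int\theta(g,\phi)\overline{f(g)}\,dg=0.$$

*Proof.* A point near the cusp is $a(t)hz_0$, where $z_0$ is a base point, $t\asymp\sqrt y$, and $h$ stays in a compact set. Put $F=\omega(g,h)(\varphi_{KM}\otimes\phi)$. By Poisson summation, the value of $\theta$ there is $t^{2r}\sum_{\eta,x_0}\widehat F(t\eta,x_0)$.

The terms with $\eta=0$ vanish for every $g$, by (4.2). For any $A$, the remaining sum is bounded by $t^{-A}$ times a Schwartz seminorm of $F$. These seminorms grow moderately in $g$, which proves the first assertion.

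The representation $\pi_\infty$ has a non-zero theta lift to $\mathrm U(n,0)$. By Paul's theorem [P], an irreducible representation of $\mathrm U(r,r)$ has a non-zero lift for exactly one signature of dimension $n$. So its lift to $\mathrm U(n-1,1)$ is zero, and the integral vanishes. ∎

### 4.2 Its Fourier coefficients at the boundary

Fix any hermitian $r\times r$ matrix $T$ and $a\in\mathrm{GL}_r(\mathbb C)$. For $0<c\le1$, put
$$\theta_c=\sum_{T(x)=T}\phi(x)\varphi_c(xa),\qquad\Psi_c=\sum_{T(x)=T}\phi(x)\psi_c(xa).$$
By (A2), only linearly independent tuples occur. Let $S\subset\overline X(\mathbb C)$ be the union of the images of their $\mathbb D_x$ and of those boundary components whose vector $\ell$ is orthogonal to one of them.

**Proposition 4.2.** *The set $S$ is closed, and the following hold.*

1. *Locally uniformly in $c$, the forms $\theta_c$, $\partial_c\theta_c$, $\Psi_c$ and $d\Psi_c$ are $O(e^{-\epsilon y})$ for some $\epsilon>0$.*
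2. *The sums of the norms of the terms of $\theta_c$ and $\Psi_c$ are $O((y/c)^A)$ for some $A$. Outside any neighborhood of $S$, they are $O(e^{-\epsilon y/c})$.*
3. *The mass of $\theta_c$ is bounded independently of $c$. As $c\to0$, one has $\theta_c\to\delta_{Z_T(\phi)}$ as currents on $\overline X(\mathbb C)$.*

*Proof.* Let $M(x)$ be the sum of the majorants at $z$ of the components of $xa$. Each term, and each derivative in part 1, is bounded by a polynomial in $M(x)$ and $c^{-1}$ times
$$\exp\Big(-\frac{2\pi}{c}\big(M(x)-\operatorname{tr}a^*Ta\big)\Big).$$
The exponent is non-positive and vanishes exactly on $\mathbb D_x$. Near a cusp,
$$M(x)\asymp y^{-1}|\alpha|^2+|x_0|^2+y|\beta|^2 .$$
Counting lattice points gives the polynomial bound in part 2. It also shows that, for large $y$, the terms with $\beta\ne0$ contribute $O(e^{-\epsilon y/c})$, and that their cycles stay away from the cusp. On a compact subset of $X(\mathbb C)$ disjoint from $S$, the quantity $M(x)-\operatorname{tr}a^*Ta$ has a positive lower bound. This proves part 2 and shows that $S$ is closed.

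It remains to study the terms with $\beta=0$. Here $T(x_0)=T$, so only finitely many $x_0$ occur. The vector $s_\alpha(\sigma)=(xa,\mathfrak z)\in\mathbb C^r$ is an affine function of $\bar\alpha$ and $\sigma$, independent of $\tau$. Moreover $u=cy/4\pi$ and $\partial\lambda=\partial\log y$. By (2.1), this part of $\theta_c$ is a finite sum of expressions
$$D(\sigma,u)\,\kappa\wedge\nu,\qquad D(\sigma,u)=u^{-j/2}\sum_\alpha\phi(\alpha\ell+x_0)\,P\big(s_\alpha(\sigma)/\sqrt u\big).\tag{4.3}$$
Here $0\le j\le2r$, the function $P$ is a polynomial times a Gaussian, $\kappa$ is a constant form in $d\sigma$ and $d\bar\sigma$, and $\nu$ is a bounded form independent of $c$.

For $u\ge1$, apply Poisson summation in $\alpha$. The zero frequency vanishes by (4.2), so $D(\sigma,u)=O(e^{-\epsilon u})$. The same argument applies to $\Psi_c$ and to the derivatives. This proves part 1.

For $u\le1$, note that $\sigma\mapsto s_\alpha(\sigma)$ is either surjective or nowhere zero. Otherwise a non-trivial linear combination of the $x_i$ would vanish. In both cases $u^{-r}P(s_\alpha/\sqrt u)$ has bounded $L^1$-norm on our compact set of $\sigma$. All but finitely many terms are $O(u^{-r}e^{-\epsilon|\alpha|^2/u})$ there. Combining the two ranges of $u$, we obtain
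$$\sup_{u>0}\int|D(\sigma,u)|\,d\sigma<\infty .$$

Now use the coordinates $(\sigma,y,\arg q)$. The measure $|q|^{-2}d^2q\,d\sigma$ is a constant multiple of $dy\,d(\arg q)\,d\sigma$. By (4.1), the mass of (4.3) on $\{y\ge Y\}$ is
$$O\Big(\int_Y^\infty y^{-2}\,dy\Big)=O(Y^{-1}),$$
uniformly in $c$. On compact subsets of $X(\mathbb C)$, the mass is bounded and $\theta_c$ converges to the special cycle, by Section 2.2. Together these prove part 3. ∎

## 5 The archimedean height

Fix a Kähler metric on $\overline X(\mathbb C)$. Let $\mathcal G$ be the Green operator of the Laplacian, composed with the dual Lefschetz operator. By the Kähler identities, we can normalize it so that $dd^c\mathcal G\nu=\nu$ for every exact $(r,r)$-current $\nu$. It is its own transpose for the wedge pairing. Its kernel is smooth off the diagonal and is $O(\operatorname{dist}^{2-2(n-1)})$. Put
$$J(\nu_1,\nu_2)=\int_{\overline X(\mathbb C)}\mathcal G\nu_1\wedge\bar\nu_2 .$$

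**Lemma 5.1.** *For $\nu_1\in\mathcal B$, the coefficients of $\mathcal G\nu_1$ on $\overline X(\mathbb C)$ are $O(\|\nu_1\|)$. Hence*
$$|J(\nu_1,\nu_2)|\ll\|\nu_1\|\operatorname{mass}(\nu_2),$$
*and likewise with the indices exchanged. In particular, $J$ is continuous on $\mathcal B\times\mathcal B$.*

*Proof.* By (4.1), the coefficients of $\nu_1$ are $O(\|\nu_1\|\,|q|^{-2}|\log|q||^{-4})$ near the boundary. Integrating the kernel over the $n-2$ complex variables $\sigma$ gives $O(1+|\log|q-q_0||)$. So it suffices to bound
$$\int_{|q|<1/2}\frac{1+|\log|q-q_0||}{|q|^2\,|\log|q||^4}\,d^2q$$
uniformly for bounded $q_0$. Where $|q-q_0|\ge|q|/2$, the numerator is $O(|\log|q||)$ and the integral converges. On the remaining region $|q|\asymp|q_0|$, and the integral is $O((1+|\log|q_0||)^{-3})$. ∎

Return to the cycles $Z_1,Z_2$ of Section 3. Choose $a_1,a_2\in\mathrm{GL}_r(\mathbb C)$ and put $a=\operatorname{diag}(a_1,a_2)$. Let $\theta_{i,c}$, $\Psi_{i,c}$ and $S_i$ be attached to $(T_i,a_i,\phi_i)$ as in Section 4.2.

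**Proposition 5.2.** *For all $T_1,T_2$,*
$$\langle Z_1,Z_2\rangle={\sum_T}'\big(I_f(T,\Phi)+I_\infty(T,a,\Phi)\big)-J(\theta_{1,1},\theta_{2,1}).$$

*Proof.* By (A2), no non-zero vector is orthogonal to a tuple from each of the two supports. Hence $S_1\cap S_2=\emptyset$.

Multiply $\Psi_{i,c}$ by a cut-off function of $y/Y$, and let $Y\to\infty$. By Proposition 4.2(1), the truncated forms and their images under $dd^c$ converge in mass. Thus (2.2) holds as an identity of currents on $\overline X(\mathbb C)$, and $\theta_{i,c}-\theta_{i,c'}$ is exact. Letting $c'\to0$ shows that $\theta_{i,c}-\delta_{Z_i}$ is exact. By Proposition 3.1, $\theta_{i,c}$ is itself exact, so $dd^c\mathcal G\theta_{i,c}=\theta_{i,c}$.

The forms $\mathcal G\theta_{i,c}$ have bounded coefficients. The same cut-off therefore justifies integration by parts, and we get
$$c\,\partial_cJ(\theta_{1,c},\theta_{2,c})=\int_{X(\mathbb C)}\big(\Psi_{1,c}\wedge\bar\theta_{2,c}+\theta_{1,c}\wedge\bar\Psi_{2,c}\big).\tag{5.1}$$
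The integrand is $\sum_T'\sum_{T(x)=T}\Phi(x)\psi_c(xa)$. Since $S_1$ and $S_2$ are disjoint, Proposition 4.2(2) bounds the sum of the norms of its terms by $O(e^{-\epsilon y/c})$. We may thus integrate termwise against $dc/c$, which gives
$$J(\theta_{1,1},\theta_{2,1})-\lim_{c\to0}J(\theta_{1,c},\theta_{2,c})={\sum_T}'I_\infty(T,a,\Phi).\tag{5.2}$$

To find the limit, choose smooth functions $\chi_i$ with disjoint supports and with $\chi_i=1$ near $S_i$. By Proposition 4.2, $(1-\chi_i)\theta_{i,c}\to0$ in $\mathcal B$, while all masses stay bounded. By Lemma 5.1 we may replace $\theta_{i,c}$ by $\chi_i\theta_{i,c}$ in the limit. The kernel of $\mathcal G$ is smooth on $\operatorname{supp}\chi_1\times\operatorname{supp}\chi_2$, so the limit is $J(\delta_{Z_1},\delta_{Z_2})$.

Finally, $-\mathcal G\delta_{Z_1}$ is a Green current as in Section 2.4. The two complex embeddings of $\mathbb F$ contribute equally, each with the factor $\frac12$. So the archimedean part of $\langle Z_1,Z_2\rangle$ is $-J(\delta_{Z_1},\delta_{Z_2})$. The result follows from (5.2) and Proposition 3.2. ∎

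## 6 The inner product formula

For an admissible pair, consider the function
$$\mathbf H(g_1,g_2)=C_K\,E'\big(\iota(g_1,g_2),0,\Phi\big)-J\big(\theta(g_1,\phi_1),\theta(g_2,\phi_2)\big).\tag{6.1}$$
By Lemmas 4.1 and 5.1, it is continuous, of moderate growth, and left invariant under $G'(\mathbb Q)^2$. It has weight $(\chi,\bar\chi)$. It is right invariant under any open subgroup $K'$ of the standard maximal compact subgroup of $G'(\mathbb A_f)$ that fixes $\phi_1$ and $\phi_2$.

Let $M^\circ$ consist of the elements $m(a)$, where $a$ is a finite adelic matrix that is trivial at $R$ and at the non-split primes. The action of $M^\circ\times M^\circ$ preserves admissibility. We have
$$G'(\mathbb A)=G'(\mathbb Q)\,G'(\mathbb R)\,M^\circ K'.\tag{6.2}$$
Indeed, strong approximation for $\mathrm{SU}(r,r)$ reduces this to determinants. There it follows from Hilbert's Theorem 90 and the fact that split primes outside $R$ represent every ray class of $\mathbb F$.

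*Proof of Theorem 1.1(1).* Homological triviality is Proposition 3.1. Let $g_i=g_{i,\infty}m_i$ with $m_i\in M^\circ$. Since $J$ is continuous, its Fourier coefficients in (6.1) are obtained by pairing those of the two theta functions. By (E1), (E2) and Proposition 5.2, the coefficient of $\mathbf H$ of index $(T_1,T_2)$ is
$$\big\langle Z_{T_1}(\omega(m_1)\phi_1),Z_{T_2}(\omega(m_2)\phi_2)\big\rangle\,\mathcal W_{T_1}(g_{1,\infty})\overline{\mathcal W_{T_2}(g_{2,\infty})}.\tag{6.3}$$
Together with (6.2), this shows that $\mathbf H$ is holomorphic in $g_1$ and antiholomorphic in $g_2$. ∎

Let $\mathcal M$ be the finite-dimensional space of holomorphic forms of weight $\chi$ and level $K'$ with expansions
$$F(g_\infty m)=\sum_{T>0}a_T(F,m)\,\mathcal W_T(g_\infty)\qquad(m\in M^\circ).$$
We have shown that $\mathbf H\in\mathcal M\otimes\overline{\mathcal M}$. By (6.2), the functionals $a_T(\cdot,m)$ span the dual of $\mathcal M$.

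**Definition 6.1.** For $f\in\pi$, choose finitely many $\lambda_j,T_j,m_j$ such that
$$\int F\bar f\,dg=\sum_j\lambda_j\,a_{T_j}(F,m_j)\quad\text{for all }F\in\mathcal M.$$
The *arithmetic theta lift* is the cycle $\Theta(f,\phi)=\sum_j\lambda_jZ_{T_j}(\omega(m_j)\phi)$.

Theorem 1.1 holds for every such choice. If the generating series of the $Z_T(\phi)$ is modular in the Chow group of $\overline X$, the class of $\Theta(f,\phi)$ is independent of the choice and is the lift of Kudla and Liu. For modularity on the open variety see Raum [R]; we do not use it.

*Proof of Theorem 1.1(2).* By (6.3) and Definition 6.1,
$$\big\langle\Theta(f_1,\phi_1),\Theta(f_2,\phi_2)\big\rangle=\iint\mathbf H(g_1,g_2)\overline{f_1(g_1)}f_2(g_2)\,dg_1dg_2 .$$
The second term of (6.1) contributes zero, by Lemma 4.1 and the continuity of $J$. The first term is evaluated by (E3). By (A3) and Proposition 3.1, at every prime one of the two closures is neutral. So Lemma 2.3 gives the last assertion. ∎

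Part 3 follows from Proposition 7.1 below and Proposition 3.1, taking spherical data outside $R$ and $K$ small enough at $R$.

*Proof of Corollary 1.2.* Choose data as in part 3, and put $\Theta_i=\Theta(f_i,\phi_i)$. Then $\langle\Theta_1,\Theta_2\rangle\ne0$.

Let $t\in\mathbb T\setminus\mathfrak m_\pi$. The pair $(t\phi_1,t\phi_2)$ is admissible and is fixed by the same group $K'$. With the same choices in Definition 6.1, we have $t\Theta_i=\Theta(f_i,t\phi_i)$. By (7.1) below, the product of the local integrals is multiplied by $|t\bmod\mathfrak m_\pi|^2$. Hence $\langle t\Theta_1,t\Theta_2\rangle\ne0$.

By Lemma 2.3, no such $t$ annihilates the Chow classes of both $\Theta_1$ and $\Theta_2$. So one of them is non-zero in the localization at $\mathfrak m_\pi$. Both are pulled back from $\overline{\mathrm{Sh}}_K$, which proves the corollary. ∎

## 7 Calculation of the local zeta integrals

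**Proposition 7.1.** *For each $p\in R$ there are $f\in\pi_p$ and $\phi_1,\phi_2\in\mathcal S(V_p^r)$ that satisfy (A2) and (A3) at $p$, with $\mathfrak Z_p(f,f,\phi_1,\phi_2)\ne0$. If $p$ is not exceptional, both functions can be taken reduced at both primes above $p$.*

### 7.1 Godement–Jacquet integrals

Using dual bases of $L_{\bar{\mathfrak p}}$ and $L_{\mathfrak p}$, write $x\in V_p^r$ as a pair $(x',x'')$ of $n\times r$ matrices. An element $h\in\mathrm{GL}_n(\mathbb Q_p)$ acts by $(hx',{}^th^{-1}x'')$. Fourier transformation in $x''$ turns $\phi$ into a function $\phi^\flat\in\mathcal S(M_n(\mathbb Q_p))$. For a suitable identification $G'(\mathbb Q_p)=\mathrm{GL}_n(\mathbb Q_p)$, the pair $(g,h)$ acts by
$$\phi^\flat(Y)\longmapsto|\det g|^r|\det h|^{-r}\phi^\flat(h^{-1}Yg).$$

By Fourier inversion, $\phi$ is reduced at $\bar{\mathfrak p}$ exactly when $\phi^\flat$ vanishes on singular matrices. It is reduced at $\mathfrak p$ exactly when the Fourier transform of $\phi^\flat$ vanishes on them.

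Put $\varrho=\bar\pi_p$ and
$$\mathsf A(\phi)=\int_{\mathrm{GL}_n(\mathbb Q_p)}\phi^\flat(Y)\,|\det Y|^r\varrho(Y)\,d^\times Y.$$
This is the Godement–Jacquet integral at $s=\frac12$ [GJ]. It converges absolutely because $\varrho$ is tempered. A change of variables in (2.3) gives
$$\mathfrak Z_p=(\text{non-zero constant})\cdot\big\langle\mathsf A(\phi_1)\bar f_1,\mathsf A(\phi_2)\bar f_2\big\rangle,\qquad\mathsf A(h\phi)=\varrho(h)\mathsf A(\phi).\tag{7.1}$$
We also use the local functional equation. For a tempered representation, its $\gamma$-factor at $\frac12$ is finite and non-zero.

Let $\zeta$ be the element of the Bernstein center of $G(\mathbb Q_p)$ [BD] that acts on an irreducible representation by
$$\prod_\mu\big(\mu(p)-p^{1/2}\big)\big(\mu(p)-p^{-1/2}\big),$$
where $\mu$ runs over the unramified characters in its supercuspidal support. Then $\zeta(\varrho)\ne0$ unless $p$ is exceptional.

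**Lemma 7.2.** *For every $\phi$, the function $\zeta\phi$ is reduced at both primes above $p$.*

*Proof.* Fix $\ell$. The integrals of Definition 2.1 define an $N_\ell$-invariant map from $\mathcal S(V_p^r)$ to functions on $(\ell^\perp/\ell)^r$. The Levi element that scales $\ell$ by $t$ and fixes a complement acts on the image by $|t|^r$. So the map factors through a quotient of the normalized Jacquet module on which $\mathrm{GL}_1$ acts by
$$|t|^{r-(n-1)/2}=|t|^{1/2}.$$
The Bernstein center is compatible with the Jacquet functor, so $\zeta$ kills this quotient. For the other prime, the exponent is $-\frac12$. ∎

### 7.2 Proof of Proposition 7.1

*The case $p\ne p_1,p_2$.* Choose a principal congruence subgroup $K_0$ and a non-zero vector $f\in\pi_p^{K_0}$. Let $\phi_2^\flat$ and the Fourier transform of $\phi_1^\flat$ both be the characteristic function of $K_0$. Then (A3) holds.

The operator $\mathsf A(\phi_2)$ is a non-zero multiple of the projector onto $\varrho^{K_0}$. By the functional equation, so is $\mathsf A(\phi_1)$. Hence $\mathfrak Z_p\ne0$. If $p$ is not exceptional, we may replace $\phi_i$ by $\zeta\phi_i$.

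*The case $p=p_1$ or $p_2$.* Now $\varrho$ is unramified and tempered, so $\zeta(\varrho)\ne0$. We must apply $\zeta$ without losing control of the support. Let $\Omega$ be the set of
$$x'=\binom{1}{\gamma'}a,\qquad x''=\binom{\gamma''}{1}d,\qquad a,d\in\mathrm{GL}_r(\mathbb Q_p),\quad\gamma',\gamma''\in pM_r(\mathbb Z_p).$$
Put $w=\left(\begin{smallmatrix}0&1_r\\1_r&0\end{smallmatrix}\right)$. Then $\det T\neq0$ on $\Omega\times w\Omega$.

Let $P_0\subset\mathrm{GL}_n(\mathbb Z_p)$ be the parahoric subgroup with lower left block divisible by $p$, and let $e_0$ be its idempotent. Put $M=\mathrm{GL}_r(\mathbb Q_p)^2$ and $M_0=\mathrm{GL}_r(\mathbb Z_p)^2$. The set $\Omega$ is stable under $P_0$ and under the semigroup
$$M^+=\{\operatorname{diag}(a,d):\|d\|\,\|a^{-1}\|\le1\}.$$
So the span $\mathcal H^+$ of the double cosets $P_0mP_0$, with $m\in M^+$, preserves functions supported in $\Omega$.

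We recall the following facts from [BD] and [BK, §7]. The operator $U=[P_0\operatorname{diag}(1,p)P_0]$ is invertible. The algebra $\mathcal H^+[U^{-1}]$ is a copy of the spherical Hecke algebra of $M$, and it contains the image of the Bernstein center. Moreover, $\varrho^{P_0}$ maps isomorphically onto the $M_0$-invariants of the Jacquet module for the lower parabolic, compatibly with this algebra.

In particular, $U^k\zeta e_0\in\mathcal H^+$ for large $k$.

Let $\phi_0$ be the characteristic function of the part of $\Omega$ where $a\in\mathrm{GL}_r(\mathbb Z_p)$ and $d\in p^{-1}\mathrm{GL}_r(\mathbb Z_p)$. It is $P_0$-invariant. Put
$$\phi_1=U^k\zeta\phi_0,\qquad\phi_2=w\phi_1.$$
These functions satisfy (A2), and both are reduced at both primes by Lemma 7.2.

It remains to compute $\mathsf A(\phi_0)$. Let $\xi$ be the Fourier transform of the characteristic function of $p^{-1}\mathrm{GL}_r(\mathbb Z_p)$. It is supported in $M_r(\mathbb Z_p)$ and is periodic modulo $p$. We have $\phi_0^\flat\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)=\xi(d)$ if $a\in\mathrm{GL}_r(\mathbb Z_p)$, $b$ is integral and $p\mid c$, and $\phi_0^\flat=0$ otherwise. Block triangular factorization replaces $d$ by $d-ca^{-1}b\equiv d\pmod p$. Up to a positive constant, therefore,
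$$\mathsf A(\phi_0)=\int_{\mathrm{GL}_r(\mathbb Q_p)}\xi(d)\;e_0\,\varrho(\operatorname{diag}(1,d))\,e_0\;d^\times d .$$

Each constituent of the normalized Jacquet module of $\varrho$ has the form $\varrho_1\boxtimes\varrho_2$, with both factors unramified and tempered. On its spherical vector, this operator acts by
$$\int\xi(d)\,|\det d|^{r/2}\varrho_2(d)\,d^\times d.$$
This is the Godement–Jacquet integral for $\mathrm{GL}_r$ at $s=\frac12$. By the functional equation, it is a non-zero multiple of the integral of a spherical matrix coefficient over $p^{-1}\mathrm{GL}_r(\mathbb Z_p)$, and so it is non-zero.

Thus $\mathsf A(\phi_0)$ is invertible on $\varrho^{P_0}$. The same holds for $\mathsf A(\phi_1)=\zeta(\varrho)\varrho(U)^k\mathsf A(\phi_0)$. Choose $f$ such that $\mathsf A(\phi_1)\bar f$ is a non-zero spherical vector $v$. Then $\mathsf A(\phi_2)\bar f=\varrho(w)v=v$, and $\mathfrak Z_p\ne0$ by (7.1). ∎
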